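# Lie–Schwinger block-diagonalization at a first-order quantum phase transition: analytic continuation of the ground-state energy to the false vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quantum spin systems in dimension $d\ge1$ that are small finite-range perturbations of a classical model with two ground states obeying the Peierls condition. No symmetry is assumed. An external field $h$ drives a first-order transition at some value $h_c$. We prove that the ground-state energy per site continues analytically from $h>h_c$, around $h_c$, to the metastable side. The domain is a disk minus a cusp of width $\exp(-c|h-h_c|^{-d})$ about the metastable axis. Up to this cusp, this is the analytic structure predicted by Langer. The continuation is a limit of simple eigenvalues of the complex finite-volume Hamiltonians, and its Taylor series at $h_c$ is of Gevrey order $1/d$ and Borel summable. For a field coupled to the density of flipped spins and almost every perturbation, the Gevrey order is optimal, and so is the width of the cusp up to the constant $c$.

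## 1 Introduction: Models and Results

Del Vecchio, Fröhlich, Pizzo and Rossi [DFPR] proved that the ground-state energy of a weakly coupled quantum chain with one gapped vacuum is analytic in a disk independent of the length of the chain. They applied the local Lie–Schwinger conjugations of [FP] to complex Hamiltonians. Here we ask what replaces the disk when two vacua compete, so that the energy has a kink.

The expected answer goes back to Langer [L]. The energy of each phase should have an essential singularity at the transition point. It should nevertheless continue *around* that point, to a plane cut along the metastable axis. The values near the cut then define the energy of the false vacuum; see also Callan and Coleman [CC], and Rutkevich [R] for the Ising chain. For the Ising field theory, Fonseca and Zamolodchikov [FZ] call this the standard analyticity assumption and support it numerically.

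The rigorous results stop short of this picture. For classical models at low temperature, Isakov [I] and Friedli and Pfister [FrP] proved that there is no continuation *through* the transition point. Pirogov–Sinai theory with complex parameters gives analyticity up to the coexistence curve, on which the partition function zeros accumulate [BBCK]. The quantum theory [BKU, DFF] describes the stable phases. Yin, Surace and Lucas [YSL] bounded false-vacuum lifetimes from below for real fields. We know of no published proof of Langer's continuation for a lattice system with finite-range interactions. We give one for quantum systems at zero temperature.

The proof has two parts.

- We block-diagonalize with respect to both vacua at once, removing only the terms that create subcritical droplets. This part uses the Lie–Schwinger series [DFFR, FP], interaction norms as in [BHM, ADHH, DKLOR], and a counterterm in the manner of Moser [M]. For real fields it is close in spirit to [YSL].
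- Supercritical droplets are resonant and cannot be removed. We control them by rotating the time axis, an idea familiar from the anharmonic oscillator [Si]. Near the cut the rotated evolution is almost unitary, and its damping is exponentially weak compared with the hopping. Proposition 3.1 is a volume-uniform stability theorem for this situation. It combines a space-time polymer expansion, as in [KT, Y], with time-dependent weights of Combes–Thomas type [CT].

### 1.1 A family of two-phase quantum lattice systems

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$. Each site carries the space $\mathbb C^{q}$, with a fixed orthonormal basis containing two vectors labelled $+$ and $-$. A configuration $\sigma$ assigns a basis label to each site.

A configuration on a set of sites is *pure* if it is identically $+$ or identically $-$, and *mixed* otherwise. The two pure configurations on $\Lambda$ define vectors $\Omega^\pm$. A site $x$ is a *defect* of $\sigma$ if $\sigma$ is mixed on the set formed by $x$ and its nearest neighbours. Let $W(\sigma)$ be the number of defects, and put
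$$n_x=1-|+\rangle\langle+|_x,\qquad N=\sum_x n_x .$$

Let $B_x$ be the cube of fixed radius $r_0\ge1$ centred at $x$. We study
$$H_L(h)=H_0+V+hM,\qquad H_0=\sum_x\phi_x,\quad V=\sum_x v_x,\quad M=\sum_x m_x,$$
where $\phi_x,v_x,m_x$ are the translates of self-adjoint matrices $\phi,v,m$ acting on $B_0$. We assume:

**(H1)** $\phi$ is diagonal and vanishes on the two pure configurations, and $H_0\ge W$ for all large $L$ (Peierls condition).

**(H2)** The expectations $m_\pm$ of $m$ in the two pure configurations satisfy $m_--m_+=1$.

The matrix $v$ is small but otherwise arbitrary. The basic example is the quantum Ising model
$$\sum_{\langle xy\rangle}(1-\sigma^3_x\sigma^3_y)-\lambda\sum_x\sigma^1_x+hN .$$
For real $h$, the ground-state energy per site
$$\varepsilon(h)=\lim_{L\to\infty}L^{-d}\min\operatorname{spec}H_L(h)$$
exists by the usual subadditivity argument. It is concave, and the convergence is locally uniform.

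### 1.2 Main results

Define
$$\mathcal D(c,r)=\big\{w\in\mathbb C:\ 0<|w|<r,\ \operatorname{dist}(w,(-\infty,0])>\exp(-c|w|^{-d})\big\}.$$
For small $r$, this set meets each circle $|w|=\text{const}<r$ in one arc through the positive axis, so it is connected. Throughout we write $w=|w|e^{2i\psi}$ with $|\psi|<\pi/2$.

**Theorem 1.** *Assume (H1) and (H2). There are $\lambda_0,\rho_0,c,C>0$ such that, if $\|v\|<\lambda_0$, there are real numbers $h_L\to h_c$ with the following properties. Put $\mathcal D=\mathcal D(c,\rho_0)$.*

1. *The transition at $h_c$ is of first order: $\varepsilon'(h_c-)-\varepsilon'(h_c+)\ge\frac12$.*
2. *For $w\in\mathcal D$ and $L>|w|^{-d}$, the operator $H_L(h_L+w)$ has an algebraically simple eigenvalue $E_L(w)$ such that every other eigenvalue $E'$ obeys*
$$\operatorname{Re}\big[e^{-i\psi}(E'-E_L(w))\big]\ge\tfrac1{64}\operatorname{dist}(w,(-\infty,0])^2 .$$
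*It is holomorphic in $w$, and it is the ground-state energy for $w>0$.*
3. *$L^{-d}E_L$ converges locally uniformly on $\mathcal D$ to a bounded holomorphic function $\varepsilon_+$. One has $\varepsilon_+(w)=\varepsilon(h_c+w)$ for $w>0$, and $|\operatorname{Im}\varepsilon_+(w)|\le C|\operatorname{Im}w|$ on $\mathcal D$.*
4. *There are real numbers $a_n$ such that, for all $n\ge0$ and $w\in\mathcal D$,*
$$\Big|\varepsilon_+(w)-\sum_{k<n}a_kw^k\Big|\le C^{n+1}(n!)^{1/d}|w|^n. \tag{1.1}$$
*For small $w>0$, the Borel sum of $\sum a_nw^n$ exists and equals $\varepsilon(h_c+w)$.*

Exchanging $+$ with $-$ and $(h,m)$ with $(-h,-m)$ gives the same result for the branch $h<h_c$.

**Theorem 2.** *Let $M=N$. For Lebesgue-almost every self-adjoint $v$ with $\|v\|<\lambda_0$, the following hold.*

1. *$0<\limsup_n\big(|a_n|/(n!)^{1/d}\big)^{1/n}<\infty$. In particular, $\varepsilon_+$ is singular at $0$.*
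2. *There is $c'<\infty$ such that, for every small $r>0$, some domain $\mathcal O\Subset\mathcal D(c',r)$ meeting the positive axis has this property: for infinitely many $L$, the ground-state energy of $H_L(h_L+w)$ has no holomorphic extension to $\mathcal O$.*

So the cusp cannot be removed from the finite-volume statement, and its width has the right order. On the edge of the cusp, $\varepsilon_+$ is the energy density of the false vacuum up to an exponentially small error (Remark 3.3).

The results have limits. We do not compute the exponentially small imaginary part of $\varepsilon_+$ on the edge of the cusp. Theorem 2 makes no claim about any particular $v$. Unlike [DFPR], we treat only finite-dimensional spins.

Section 2 constructs the normal form. Section 3 proves the two theorems, and the Appendix proves Proposition 3.1.

**Notation**

1) Functions of configurations are identified with diagonal operators, and $\operatorname{Re}O=\frac12(O+O^*)$.

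2) "Connected" refers to the nearest-neighbour graph. Distances are taken in the sup norm.

3) Unless stated otherwise, constants $C,c_1,c_2,\dots$ depend only on $d,q,r_0,\phi,m$. The value of $C$ may change from line to line.

4) From now on we also allow non-self-adjoint $v$. This is needed for Theorem 2.

## 2 Local conjugations for two vacua

### 2.1 Definitions and formal aspects

A *monomial* is an operator $\mu=|\sigma\rangle\langle\sigma'|_X$ together with its support $X=X_\mu$, which is a nonempty connected set. We call $\sigma'$ the input and $\sigma$ the output. An *interaction* is a translation-invariant family $B=(B_\mu)$ of complex numbers, and we also write $B$ for the operator $\sum_\mu B_\mu\mu$. It is *Hermitian* if $B_{\mu^*}=\overline{B_\mu}$. Put
$$\|B\|_\kappa=\sum_{\mu:\,0\in X_\mu}e^{\kappa|X_\mu|}|B_\mu|=\frac1{|\Lambda|}\sum_\mu|X_\mu|e^{\kappa|X_\mu|}|B_\mu|,$$
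$$\|B\|'_\kappa=\sum_{\mu:\,0\in X_\mu}|X_\mu|e^{\kappa|X_\mu|}|B_\mu| .$$
The operator norm of $B$ is at most $|\Lambda|\,\|B\|_0$, and $\|B\|'_{\kappa-s}\le s^{-1}\|B\|_\kappa$. We regard $V$ and $M$ as interactions supported on the cubes $B_x$, and $N$ as one supported on single sites.

The product of two monomials with overlapping supports is zero or a monomial on the union of the supports. This defines the commutator of two interactions. Summing over a site of the overlap gives
$$\|[B,B']\|_{\kappa-s}\le\frac{4}{es}\|B\|_\kappa\|B'\|_\kappa\qquad(0<s\le\kappa). \tag{2.1}$$
Apply this $k$ times with $s/k$ in place of $s$, and use $k^k\le e^kk!$. For $\|S\|_\kappa\le s/8$ we obtain
$$\sum_{k\ge1}\frac1{k!}\|\mathrm{ad}_S^kB\|_{\kappa-s}\le\frac8s\|S\|_\kappa\|B\|_\kappa . \tag{2.2}$$

A monomial is of *defect type* if its input and output are both mixed. An interaction is of defect type if all its monomials are. Such an interaction annihilates $\Omega^\pm$.

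If a configuration is mixed on a connected set $X$, then $X$ contains a defect, and also a site with label different from $+$. Hence, for $\mu$ of defect type and $J$ diagonal, the Cauchy–Schwarz inequality gives
$$|\langle\xi,\mu J\xi\rangle|\le\|J\|\sum_{x\in X_\mu}\langle\xi,n_x\xi\rangle. \tag{2.3}$$
The same bound holds with $n_x$ replaced by the indicator that $x$ is a defect.

For $Y\subseteq\Lambda$, let $B_Y$ denote the part of $B$ with supports in $Y$. For $D$ of defect type we get
$$|\langle\xi,D_Y\xi\rangle|\le\|D\|_0\langle\xi,W\xi\rangle. \tag{2.4}$$

Fix an integer $K$ with $|B_0|\le K\le L-2$. An interaction is *large* if all its supports have more than $K$ sites. It is *off-diagonal* if each of its monomials has one pure side and one mixed side, and the two sides differ at no more than $K$ sites.

**Lemma 2.1.** *Every interaction $B$ has a decomposition, linear in $B$ and valid as an operator identity,*
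$$B=\langle B\rangle|\Lambda|+\delta(B)N+B^{\rm def}+B^{\rm off}+B^{>} .$$
*Here $\langle B\rangle$ and $\delta(B)$ are numbers of modulus at most $\|B\|_0$. The last three terms are of defect type, off-diagonal and large, respectively. Their norms $\|\cdot\|_\kappa$ are at most $C\|B\|_\kappa$ for $1\le\kappa\le4$. One has $\delta(M)=\delta(N)=1$. If $B$ is Hermitian, the two numbers are real and the three interactions are Hermitian.*

*Proof.* Put the monomials with $|X|>K$ into $B^>$. Among the others, only those with two pure sides need rewriting.

For $|-\rangle\langle+|_X$, choose a site $y\notin X$ adjacent to $X$ and insert $1=\sum_s|s\rangle\langle s|_y$. Each of the $q$ resulting monomials is off-diagonal or of defect type. Treat $|+\rangle\langle-|_X$ in the same way.

For $|\omega\rangle\langle\omega|_X$ with $\omega=\pm$, order $X=\{x_1,x_2,\dots\}$ so that all the sets $X_j=\{x_1,\dots,x_j\}$ are connected. Then
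$$|\omega\rangle\langle\omega|_X=|\omega\rangle\langle\omega|_{x_1}-\sum_{1\le j<|X|}\ \sum_{s\ne\omega}|\omega\rangle\langle\omega|_{X_j}\otimes|s\rangle\langle s|_{x_{j+1}} .$$
The double sum is of defect type. Its total weight is at most $q\sum_{j\le|X|}je^{\kappa j}\le C|X|e^{\kappa|X|}$. The first term is $1-n_{x_1}$ if $\omega=+$. If $\omega=-$, it is $n_{x_1}$ minus single-site monomials of defect type.

Average over the choices of $y$ and of the ordering, so that translation invariance is preserved. Let $b_\pm$ be $|\Lambda|^{-1}$ times the sum of the coefficients of the monomials $|\pm\rangle\langle\pm|_X$ with $|X|\le K$. The claim follows with $\langle B\rangle=b_+$ and $\delta(B)=b_--b_+$. $\square$

### 2.2 The Lie–Schwinger generator

Let $z\in\mathbb C$ satisfy
$$|z|K^{1/d}\le\tfrac12, \tag{2.5}$$
and put $A=H_0+zN$. Let $\mu=|\sigma\rangle\langle\omega|_X$ be an off-diagonal monomial with pure input $\omega$. Let $\bar\sigma$ be the extension of $\sigma$ by $\omega$ to all of $\Lambda$, and define
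$$\mathcal E_\mu=A(\bar\sigma)-A(\omega),\qquad W_\mu=W(\bar\sigma).$$

The set $F=\{x:\bar\sigma_x\neq\omega\}$ satisfies $1\le|F|\le K<L$. So every coordinate line meeting $F$ contains a defect. By the Loomis–Whitney inequality, there are at least $|F|^{1-1/d}$ such lines in some direction. Therefore $|F|\le K^{1/d}W_\mu$, and (H1) and (2.5) give
$$|\mathcal E_\mu|\ge W_\mu-|z||F|\ge\tfrac12W_\mu\ge\tfrac12 . \tag{2.6}$$
This inequality expresses that the droplet is subcritical.

Given an off-diagonal interaction $R$, define
$$S=\sum_\mu\mathcal E_\mu^{-1}\,(R_\mu\,\mu-R_{\mu^*}\,\mu^*),$$
where $\mu$ runs over the off-diagonal monomials with pure input. Then $\|S\|_\kappa\le2\|R\|_\kappa$. If $z$ is real and $R$ is Hermitian, then $iS$ is Hermitian.

**Lemma 2.2.** *Let $D$ be of defect type, $1\le\kappa\le4$ and $0<s\le1$. Then, as operators,*
$$[S,A+D]=-R+\Delta+\Gamma,$$
*where $\Delta$ is of defect type and*
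$$\|\Delta\|_{\kappa-s}\le Cs^{-1}(1+\|D\|_\kappa)\|R\|_\kappa,\qquad\|\Gamma\|_\kappa\le2\|D\|'_\kappa\|R\|_\kappa .$$

The second bound loses nothing in $\kappa$. This is why the iteration below converges with exponential decay.

*Proof.* We treat $\mu=|\sigma\rangle\langle\omega|_X$. The monomials $\mu^*$ are handled symmetrically.

First, $[N,\mu]=(N(\bar\sigma)-N(\omega))\mu$. Next, for a cube $B_x$ meeting $X$,
$$[\phi_x,\mu]-\phi_x(\bar\sigma)\mu=\sum_\tau\big(\phi_x(\sigma,\tau)-\phi_x(\omega,\tau)-\phi_x(\bar\sigma)\big)\,|\sigma,\tau\rangle\langle\omega,\tau|_{X\cup B_x},$$
where $\tau$ runs over the configurations on $B_x\setminus X$. The term $\tau\equiv\omega$ vanishes, and all other terms are of defect type. At most $C|X|$ cubes meet $X$, and $\phi_x(\bar\sigma)=0$ for the others. Hence $[S,A]+R$ is of defect type, with norm $\|\cdot\|_{\kappa-s}$ at most $C\|S\|'_{\kappa-s}\le Cs^{-1}\|R\|_\kappa$.

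Now let $\mu'$ be a monomial of $D$ whose support $X'$ meets $X$. A nonzero product $\mu\mu'$ is of defect type. A nonzero product $\mu'\mu$ has mixed output, so it is of defect type unless its input is pure. Put all products of defect type into $\Delta$ and estimate them by (2.1). Put the remaining products into $\Gamma$.

If $\mu'\mu$ has pure input, then the input of $\mu'$ is $\bar\sigma|_{X'}$. This is mixed, so $X'$ contains one of the $W_\mu$ defects of $\bar\sigma$. The sum of $|X'|e^{\kappa|X'|}|D_{\mu'}|$ over such $\mu'$ is therefore at most $W_\mu\|D\|'_\kappa$. The factor $W_\mu$ is cancelled by (2.6). Since $|X\cup X'|\le|X||X'|$, the bound on $\Gamma$ follows. $\square$

### 2.3 The algorithm and its convergence

**Proposition 2.3.** *There is $\eta_*>0$, independent of $K$ and $L$, with the following property. Let $\kappa\in\{3,4\}$ and assume (2.5). Let $D$ be of defect type, let $G$ be large, and let $R,\widetilde M$ be interactions with*
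$$\|D\|'_\kappa,\ \ \|R\|_\kappa,\ \ \|\widetilde M-M\|_\kappa\ \le\ \eta_* .$$
*Then there are numbers $u,f$, an invertible operator $U$, and interactions $D_\infty$ (of defect type), $G_\infty$ (large) and $M_\infty$, such that*
$$U(A+D+R+G+u\widetilde M)U^{-1}=f|\Lambda|+A+D_\infty+G_\infty,\qquad U\widetilde MU^{-1}=M_\infty .$$
*They satisfy*
$$|u|+|f|+\|D_\infty-D\|'_{\kappa-1}+\|M_\infty-\widetilde M\|_{\kappa-1}\le C\|R\|_\kappa,$$
$$\|G_\infty\|_{\kappa-1}\le2\|G\|_\kappa+C\|R\|_\kappa,$$
$$\big|u+\delta(R)/\delta(\widetilde M)\big|\le C(\|D\|'_\kappa+\|R\|_\kappa)\|R\|_\kappa. \tag{2.7}$$
*All these objects are holomorphic in $z$ and in the data. For real $z$ and Hermitian data, $U$ is unitary, $u$ and $f$ are real, and the new interactions are Hermitian. If $R$ is of defect type, then $u=0$.*

*Proof.* Start from $(D_0,R_0,G_0,M_0)=(D,R,G,\widetilde M)$. At step $n$, put
$$u_n=-\delta(R_n)/\delta(M_n),\qquad T_n=R_n+u_nM_n,$$
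so that $\delta(T_n)=0$. Let $S_n,\Delta_n,\Gamma_n$ be given by Section 2.2, applied to $T_n^{\rm off}$ and $D_n$. Put $\Xi_n=-T_n^{\rm off}+\Delta_n+\Gamma_n$, and define
$$D_{n+1}=D_n+T_n^{\rm def}+\Delta_n,\qquad G_{n+1}=e^{\mathrm{ad}_{S_n}}(G_n+T_n^>),\qquad M_{n+1}=e^{\mathrm{ad}_{S_n}}M_n,$$
$$R_{n+1}=\Gamma_n+\sum_{k\ge2}\frac1{k!}\mathrm{ad}_{S_n}^{k-1}\Xi_n+(e^{\mathrm{ad}_{S_n}}-1)(T_n^{\rm def}+T_n^{\rm off}).$$
Commutators only enlarge supports, so $G_{n+1}$ is large. Expanding the conjugation gives
$$e^{S_n}(A+D_n+R_n+G_n+u_nM_n)e^{-S_n}=\langle T_n\rangle|\Lambda|+A+D_{n+1}+R_{n+1}+G_{n+1}. \tag{2.8}$$

Let $s_n=2^{-n-2}$ and $\kappa_n=\kappa-1+2^{-n}$, so that $\kappa_{n+1}=\kappa_n-2s_n$. Let $\eta_n=\|R_n\|_{\kappa_n}$. Suppose that $\|D_n\|'_{\kappa_n}\le1$, that $\|M_n-M\|_{\kappa_n}\le\frac12$, and that $\eta_n/s_n$ is small. Then $|\delta(M_n)|\ge\frac12$, and hence
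$$|u_n|+|\langle T_n\rangle|+\|S_n\|_{\kappa_n}\le C\eta_n,\qquad\|\Xi_n\|_{\kappa_n-s_n}\le C\eta_n/s_n .$$
Lemma 2.2 and (2.2) now yield
$$\eta_{n+1}\le C\big(\|D_n\|'_{\kappa_n}+\eta_ns_n^{-2}\big)\eta_n,$$
$$\|D_{n+1}-D_n\|'_{\kappa_{n+1}}+\|M_{n+1}-M_n\|_{\kappa_{n+1}}\le C\eta_ns_n^{-2},$$
$$\|G_{n+1}\|_{\kappa_{n+1}}\le(1+C\eta_n/s_n)(\|G_n\|_{\kappa_n}+C\eta_n).$$

For small $\eta_*$ we claim that $\eta_{n+1}\le\eta_n/8$ for all $n$. If this holds before step $n$, then $\sum_{j\le n}\eta_js_j^{-2}\le32\eta_0$. So $\|D_n\|'_{\kappa_n}$ and $\|M_n-M\|_{\kappa_n}$ are at most $C\eta_*$, and the first inequality gives the claim at step $n$.

Put $u=\sum u_n$, $f=\sum\langle T_n\rangle$ and $U=\lim e^{S_n}\cdots e^{S_0}$. The last limit exists and is invertible, because the operator norms of the $S_n$ are summable at fixed $L$. Iterating (2.8) gives the asserted identities, and summing the estimates gives the bounds. For (2.7), use $|u-u_0|\le C\eta_1$.

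Each step preserves holomorphy and Hermiticity, and the convergence is uniform. If $R$ is of defect type, then $u_0=0$, $S_0=0$ and $R_1=0$. $\square$

We use the proposition twice. The first application has $z=0$, $K=L-2$, $\kappa=4$, $D=G=0$, $R=V$ and $\widetilde M=M$. For $\|v\|<\lambda_0$ it defines $h_L:=u$, a holomorphic function of $v$, and gives
$$U_*H_L(h_L)U_*^{-1}=f_*|\Lambda|+H_0+D_*+G_*,\qquad U_*MU_*^{-1}=M_* . \tag{2.9}$$
The quantities $|h_L|$, $|f_*|$, $\|D_*\|'_3$, $\|G_*\|_3$ and $\|M_*-M\|_3$ are at most $C\|v\|$. All supports in $G_*$ have more than $L-2$ sites.

The second application gives the normal form near $h_L$.

**Corollary 2.4.** *Let $\lambda_0$ and $\rho_0$ be small. Let $0<\rho\le\rho_0$, $K=\lfloor(8\rho)^{-d}\rfloor$ and $L>\rho^{-d}$. For $|w|<2\rho$, the operator $H_L(h_L+w)$ is similar to*
$$f_{\rho,L}(w)|\Lambda|+H_0+w(1+\gamma(w))N+D(w)+G(w). \tag{2.10}$$
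*Here $D(w)$ is of defect type, all terms are holomorphic in $w$, and*
$$|f_{\rho,L}|\le C,\qquad|\gamma|\le\tfrac16,\qquad\|D\|_1\le\tfrac16,\qquad\|G\|_1\le e^{-K}.$$
*If $v$ is self-adjoint and $w$ is real, then $\gamma(w)$ is real, $D(w)$ is Hermitian, and the similarity is unitary.*

*Proof.* For $|z|<4\rho$, apply Proposition 2.3 with $\kappa=3$ and $(D,R,G,\widetilde M)=(D_*,-zN,G_*,M_*)$. By (2.9), this conjugates $H_L(h_L+u(z))$ to a scalar plus $H_0+zN+D_\infty+G_\infty$. By (2.7),
$$|u(z)-z|\le C(\|v\|+\rho)|z|\le|z|/10 .$$
Rouché's theorem shows that, for $|w|<2\rho$, the equation $u(z)=w$ has exactly one solution with $|z|<3\rho$. This solution is holomorphic in $w$ and satisfies $|z-w|\le|w|/9$. By uniqueness it is real when $w$ is real and $v$ is self-adjoint. Write it as $z=w(1+\gamma(w))$. Finally, $\|G_\infty\|_1\le e^{-K}\|G_\infty\|_2\le e^{-K}$. $\square$

## 3 Spectrum of the complex Hamiltonian and analyticity of $E_L$

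### 3.1 An isolated eigenvalue under weak damping

In the next statement the interaction $D$ may be of order one while the damping $\nu$ is arbitrarily small. What matters is that the admissible perturbation is a fixed power of $\nu$. The proof is in the Appendix.

**Proposition 3.1.** *There are $p,\nu_0>0$, depending only on $d$ and $r_0$, such that the following holds for $0<\nu\le\nu_0$. Let $A=\sum_xA_x$, where $A_x$ is diagonal, is supported in $B_x$, vanishes on the configuration $+$, and has norm at most $C$. Let $D$ be of defect type with $\|D\|_1\le1$. Assume that*
$$\operatorname{Re}(A+D_Y)\ge\nu N\qquad\text{for all }Y\subseteq\Lambda. \tag{3.1}$$
*If $\|G\|_1\le\nu^p$, then $A+D+G$ has an algebraically simple eigenvalue $E$ such that $\operatorname{Re}(E'-E)\ge\nu^2/4$ for every other eigenvalue $E'$. Moreover,*
$$|E|\le C|\Lambda|\,\nu^{-p}\|G\|_1 .$$

Rotating by half the argument of $w$ puts (2.10) into this form.

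**Lemma 3.2.** *In Corollary 2.4, let $w=|w|e^{2i\psi}$ with $0<|w|\le\rho$. Suppose that $v$ is self-adjoint and $|\psi|<\pi/2$, or that $v$ is arbitrary and $|\psi|\le\pi/4$. Then, for all $Y$,*
$$\operatorname{Re}\Big[e^{-i\psi}\big(H_0+w(1+\gamma(w))N+D_Y(w)\big)\Big]\ge\nu N,\qquad\nu:=\tfrac12|w|\cos\psi .$$

*Proof.* Let $v$ be self-adjoint and put $x=\operatorname{Re}w$. Since $|w-x|\le2\rho\cos\psi$, Cauchy's estimate gives
$$\|D(w)-D(x)\|_1\le\tfrac13\cos\psi,\qquad|\gamma(w)-\gamma(x)|\le\tfrac13\cos\psi .$$
The operator $D_Y(x)$ is self-adjoint and $\gamma(x)$ is real. By (H1) and (2.4),
$$\operatorname{Re}\big[e^{-i\psi}(H_0+D_Y(w))\big]\ge\big(1-\tfrac16-\tfrac13\big)\cos\psi\;W\ge0 .$$
In the same way,
$$\operatorname{Re}\big[e^{-i\psi}w(1+\gamma(w))\big]=|w|\operatorname{Re}\big[e^{i\psi}(1+\gamma(w))\big]\ge\tfrac12|w|\cos\psi .$$
In the second case, use the bounds on $D(w)$ and $\gamma(w)$ directly, together with $\cos\psi-\frac16\ge\frac12\cos\psi$. $\square$

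### 3.2 Analyticity: proof of Theorem 1, items 1–3

*The transition point.* Let $v$ be self-adjoint, and let $\varepsilon_L(h)=L^{-d}\min\operatorname{spec}H_L(h)$. In (2.9) we have $H_0+D_*\ge0$ by (2.4), and the operator norm of $G_*$ is at most $|\Lambda|e^{-L}$. Hence $\varepsilon_L(h_L)\ge f_*-e^{-L}$.

For small $\lambda_0$, the trial vectors $U_*^{-1}\Omega^\pm$ give
$$\varepsilon_L(h_L+w)\le f_*+e^{-L}+m_\pm w+\tfrac14|w|\qquad(w\in\mathbb R).$$
So every limit point $h_c$ of the bounded sequence $h_L$ satisfies
$$\varepsilon'(h_c+)\le m_++\tfrac14,\qquad\varepsilon'(h_c-)\ge m_++\tfrac34 .$$
A concave function has at most one such point. Therefore $h_L\to h_c$, and item 1 holds.

*The eigenvalue.* Put $c=(8p\cdot32^d)^{-1}$. Take $\rho_0\le\nu_0$ small enough that $\mathcal D$ contains the half-disk
$$\mathcal D_+=\{|w|<\rho_0,\ \operatorname{Re}w>0\}.$$
Let $w\in\mathcal D$ if $v$ is self-adjoint, and $w\in\mathcal D_+$ otherwise. Let $|w|\le\rho\le\min(4|w|,\rho_0)$. The number $\nu$ of Lemma 3.2 satisfies
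$$\nu\ge\tfrac14\operatorname{dist}(w,(-\infty,0])\ge\tfrac14\exp(-4^dc\rho^{-d}).$$
Since $K\ge\frac12(8\rho)^{-d}$, we get $\nu^p\ge4^{-p}e^{-K/4}\ge e^{-K/2}$ for small $\rho_0$.

Apply Proposition 3.1 to $e^{-i\psi}$ times the operator (2.10), with the scalar term omitted. For $L>|w|^{-d}$ this gives the simple eigenvalue $E_L(w)$, the separation stated in item 2, and the estimate
$$|L^{-d}E_L(w)-f_{\rho,L}(w)|\le Ce^{-K/2}. \tag{3.2}$$

The eigenvalue $E_L(w)$ does not depend on $\rho$, because it is the unique eigenvalue of $H_L(h_L+w)$ minimizing $\operatorname{Re}(e^{-i\psi}E)$. The spectrum and $\psi$ vary continuously, and simple eigenvalues are locally holomorphic. So $E_L$ is holomorphic in $w$, and it is jointly holomorphic in $(w,v)$ for $w\in\mathcal D_+$. For self-adjoint $v$ and $w>0$ it is the lowest eigenvalue. This proves item 2.

*The limit.* We have $|E_L|\le\|H_L\|\le CL^d$. For self-adjoint $v$ and $w>0$,
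$$L^{-d}E_L(w)\to\varepsilon(h_c+w).$$
Vitali's theorem gives locally uniform convergence on $\mathcal D$. It also gives locally uniform convergence on $\mathcal D_+\times\{\|v\|<\lambda_0\}$ for complex $v$, since the pairs with $w>0$ and $v$ self-adjoint form a set of uniqueness. We call the limit $\varepsilon_+$ in both cases.

For self-adjoint $v$, taking the expectation in an eigenvector shows that every eigenvalue $E$ of $H_L(h_L+w)$ obeys
$$|\operatorname{Im}E|\le\|M\|\,|\operatorname{Im}w|. \tag{3.3}$$
This proves item 3. $\square$

**Remark 3.3.** Let $v$ be self-adjoint, let $w<0$ be small, and put $\rho=2|w|$. Under the unitary conjugation of Corollary 2.4, $\Omega^+$ corresponds to a unit vector $\Psi$ with
$$\|(H_L(h_L+w)-f_{\rho,L}(w)|\Lambda|)\Psi\|\le|\Lambda|e^{-K}.$$
This is the false vacuum. By (3.2) and Cauchy's estimate, $f_{\rho,L}(w)$ differs from $L^{-d}E_L$ at the nearby edge of the cusp by $O(\exp(-c_1|w|^{-d}))$.

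### 3.3 The expansion at $h_c$: proof of Theorem 1, item 4

The argument also applies to complex $v$, with $\mathcal D_+$ in place of $\mathcal D$ and with the same constants.

Let $\rho_j=2^{-j}\rho_0$. By Montel's theorem, $f_{\rho_j,L}$ has a subsequential limit $f_j$, holomorphic and bounded by $C$ on $|w|<2\rho_j$. By (3.2),
$$|\varepsilon_+(w)-f_j(w)|\le C\exp(-c_1\rho_j^{-d})\qquad(w\in\mathcal D,\ \rho_j/4\le|w|\le\rho_j).$$

Put $g_0=f_0$ and $g_j=f_j-f_{j-1}$. For $j\ge1$, the function $g_j$ is bounded on $|w|<2\rho_j$ and exponentially small on the segment $[\rho_j/2,\rho_j]$. The two-constants theorem, in this scale-invariant geometry, gives $c_2\in(0,c_1]$ such that
$$|g_j(w)|\le C\tau_j\quad\text{for }|w|\le\tfrac32\rho_j,\qquad\tau_j:=\exp(-c_2\rho_j^{-d}).$$
Enlarging $C$ covers $j=0$ as well. Maximizing $t^ne^{-c_2t^d/2}$ over $t>0$ shows that
$$\sum_j\tau_j\rho_j^{-n}\le C^{n+1}(n!)^{1/d}. \tag{3.4}$$

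Let $g_{j,k}$ be the Taylor coefficients of $g_j$, and put $a_k=\sum_jg_{j,k}$. For $w\in\mathcal D$, choose $J$ with $\rho_{J+1}<|w|\le\rho_J$. Then
$$\varepsilon_+-\sum_{k<n}a_kw^k=(\varepsilon_+-f_J)+\sum_{j\le J}\sum_{k\ge n}g_{j,k}w^k-\sum_{j>J}\sum_{k<n}g_{j,k}w^k .$$
The first term is at most $C2^n\tau_J(|w|/\rho_J)^n$. By Cauchy's estimate, each $j$ in the two sums contributes at most $C(n+3)\tau_j(|w|/\rho_j)^n$. Thus (3.4) implies (1.1).

By (1.1), each $a_n$ is obtained from $\varepsilon_+$ and $a_0,\dots,a_{n-1}$ as a limit $w\downarrow0$ that is uniform in $v$. So $a_n$ is holomorphic in $v$, is real for self-adjoint $v$, and satisfies
$$|a_n(v)|\le C^{n+1}(n!)^{1/d}\qquad(\|v\|<\lambda_0). \tag{3.5}$$
Cauchy's formula also gives $\varepsilon_+^{(n)}(w)/n!\to a_n$ as $w\downarrow0$, uniformly in $v$.

For self-adjoint $v$, the domain $\mathcal D$ contains a small sector of opening $3\pi/2$. Watson's theorem (see [So]) states that a holomorphic function on a sector of opening greater than $\pi$, with remainders bounded by $C^{n+1}n!\,|w|^n$, is the Borel sum of its expansion on the bisector near $0$. It applies by (1.1). $\square$

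### 3.4 Optimality: proof of Theorem 2

*Step 1: a lower bound in one family.* Let $\pi_x^\pm$ project onto the configurations in which all nearest neighbours of $x$ have label $\pm$. Put $\sigma^1_x=|+\rangle\langle-|_x+|-\rangle\langle+|_x$ and
$$V_g=-\sum_x\big[t(1-\pi_x^+-\pi_x^-)+g\pi_x^+\big]\sigma_x^1 .$$
Fix $t>0$ so small that the corresponding matrices satisfy $\|v_g\|<\lambda_0$ for complex $|g|\le t$, and $\|V_0\|_0\le\frac12$. In this step, constants may depend on $t$.

The interaction $V_0$ is of defect type. Hence $h_L=0$ at $g=0$, and $\pm V_0\le\frac12H_0$ by (2.4). For $w>0$ and $g=0$, the ground state is $\Omega^+$, with energy $0$. Since $N\Omega^+=0$, second-order perturbation theory at fixed $L$ gives
$$\varphi_L(w):=-\tfrac12L^{-d}\,\partial_g^2E_L(w)\big|_{g=0}=L^{-d}\langle\xi,\mathcal R\xi\rangle .$$
Here $\xi=\sum_x\sigma_x^1\Omega^+$, and $\mathcal R=(H_0+wN+V_0)^{-1}$ on the orthogonal complement of $\Omega^+$.

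The Neumann series of $\mathcal R$ in powers of $V_0$ converges, and all its terms have nonnegative matrix entries. Also,
$$\frac{(-1)^n}{n!}\varphi_L^{(n)}(w)=L^{-d}\langle\xi,\mathcal R(N\mathcal R)^n\xi\rangle .$$

Let $n=k^d$ with $k\ge2$, let $w\le1/k$, and let $L$ be large. Let $Q$ be the configuration equal to $-$ on $\{0,\dots,k-1\}^d$ and $+$ elsewhere. Let $o$ be the configuration equal to $-$ only at the origin. Keeping only the translates of $o$ and $Q$ as intermediate states, and using $N(Q)=n$, we get
$$\frac{(-1)^n}{n!}\varphi_L^{(n)}(w)\ge\mathcal R(o,Q)^2\,n^n\,\mathcal R(Q,Q)^{n-1}. \tag{3.6}$$

To bound $\mathcal R(o,Q)$, fill the cube layer by layer. Layer $j$ consists of the sites with coordinate sum $j$, where $1\le j\le d(k-1)$. Its $l_j$ sites may be flipped in any order.

Each flipped site has a $-$ neighbour in the previous layer and a $+$ neighbour in the first positive coordinate direction. So each flip has amplitude $t$. At every stage, each coordinate line meets the flipped set in an interval, so $H_0+wN\le Ck^{d-1}$.

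With $b=k^{d-1}$, we therefore have $\mathcal R(Q,Q)\ge(Cb)^{-1}$. Using $l!\ge b^le^{-b}$ and $\sum l_j=n-1$, we also have
$$\mathcal R(o,Q)\ge\frac1{Cb}\prod_j l_j!\Big(\frac t{Cb}\Big)^{l_j}\ge\frac1{Cb}\Big(\frac tC\Big)^{n-1}e^{-dn}\ge c_3^n .$$
The right side of (3.6) is thus at least $(c_4k)^n\ge c_4^n(n!)^{1/d}$.

Let $L\to\infty$ and then $w\downarrow0$. By Sections 3.2 and 3.3, the left side of (3.6) tends to $\frac12(-1)^{n+1}\partial_g^2a_n(v_g)|_{g=0}$. Cauchy's estimate in $g$ then gives
$$\max_{|g|\le t}|a_n(v_g)|\ge c_5^n(n!)^{1/d}\qquad(n=k^d). \tag{3.7}$$

*Step 2: almost every $v$.* The functions
$$P_n(v)=n^{-1}\log\big(|a_n(v)|/(n!)^{1/d}\big),\qquad n=k^d,$$
are plurisubharmonic on the complex ball $\|v\|<\lambda_0$. They are uniformly bounded above by (3.5). By (3.7), they do not tend to $-\infty$ locally uniformly.

We use three standard facts of pluripotential theory.

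- Such a sequence has a subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function $P\not\equiv-\infty$ [Ho].
- Along this subsequence, $\limsup P_n=P>-\infty$ outside a pluripolar set [BT].
- A pluripolar subset of $\mathbb C^k$ meets $\mathbb R^k$ in a Lebesgue null set.

The self-adjoint matrices are a real form of the space of all matrices. Together with (3.5), this proves item 1.

*Step 3: the width of the cusp.* Fix $v$ as in item 1. Suppose that, for some $c'$ and some small $r$, the ground-state energies extend to each domain $\mathcal O$ as in item 2 for all large $L$.

By the identity theorem, the extensions are eigenvalues of $H_L(h_L+w)$. They are therefore bounded by $CL^d$ and obey (3.3). By Vitali's theorem, $\varepsilon_+$ extends to a bounded function on $\mathcal D(c',r)$, with $|\operatorname{Im}\varepsilon_+|\le C|\operatorname{Im}w|$ and $\varepsilon_+(\bar w)=\overline{\varepsilon_+(w)}$.

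Let $y(x)=2\exp(-c'(2x)^{-d})$ and $\zeta(x)=-x+iy(x)$ for $0<x\le x_0$, with $x_0$ small. The curves $\zeta$ and $\bar\zeta$, joined by a circular arc through the positive axis, bound a subdomain of $\mathcal D(c',r)$. For small $w>0$, Cauchy's formula gives
$$\frac{|\varepsilon_+^{(n)}(w)|}{n!}\le C_1^{n+1}+\frac1\pi\int_0^{x_0}\Big|\operatorname{Im}\frac{\varepsilon_+(\zeta)\,\zeta'}{(\zeta-w)^{n+1}}\Big|\,dx ,$$
where $C_1$ may depend on $c'$ and $r$.

We have $|\zeta-w|\ge x$. The imaginary parts of $\varepsilon_+(\zeta)$, $\zeta'$ and $(\zeta-w)^{-n-1}$ are at most $Cy$, $C_1x^{-d-1}y$ and $(n+1)x^{-n-2}y$, respectively. So the integrand is at most a constant times $(n+1)x^{-n-d-2}y(x)$, uniformly in $w$. Integrating and using Stirling's formula, we obtain
$$\limsup_n\big(|a_n|/(n!)^{1/d}\big)^{1/n}\le2(c')^{-1/d}.$$
For large $c'$ this contradicts item 1. $\square$

## A Appendix: proof of Proposition 3.1

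Put
$$\ell=\lceil\nu^{-2}\rceil,\qquad\alpha_*=(2d+4)\log(1/\nu),\qquad H=A+D+G .$$
The number $\ell$ serves both as a length and as a time step. Note that $\alpha_*/\ell=o(\nu)$ as $\nu\to0$. Until Step 5, constants depend only on $d$.

**Step 1: blocks and weights.** Cut each coordinate circle into arcs of length between $\ell$ and $2\ell$; use a single arc if $L<\ell$. This partitions $\Lambda$ into a set $\mathcal B$ of blocks. For $Y\subseteq\mathcal B$, let $|Y|$ be the number of blocks in $Y$. We identify $Y$ with the union of its blocks when speaking of supports, and put $H_Y=A+D_Y+G_Y$.

Call a site *excited* if its label is not $+$. For a block $b$, define
$$\chi_b(\sigma)=\max\big\{0,\ 1-\ell^{-1}\operatorname{dist}(b,\{\text{excited sites of }\sigma\})\big\},$$
with $\chi_b=0$ if no site is excited. Each site is at distance less than $\ell$ from at most $3^d$ blocks, so
$$\sum_b\chi_b\le3^dN. \tag{A.1}$$

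A connected set $X$ is covered by a walk of length at most $2|X|$. Cutting the walk into pieces of length $\ell$ shows that at most $C(1+|X|/\ell)$ blocks lie at distance less than $\ell$ from $X$. If $\sigma$ and $\sigma'$ agree outside $X$, then $\chi_b(\sigma)=\chi_b(\sigma')$ for all other blocks. Hence
$$\sum_b|\chi_b(\sigma)-\chi_b(\sigma')|\le C(1+|X|/\ell). \tag{A.2}$$

Suppose in addition that both configurations have an excited site in $X$. Then each difference is at most $\min(1,|X|/\ell)$, and so is $1-\chi_b(\sigma)$ for every block meeting $X$. In this case
$$\sum_b|\chi_b(\sigma)-\chi_b(\sigma')|+\sum_{b:\,b\cap X\ne\emptyset}(1-\chi_b(\sigma))\le C|X|/\ell. \tag{A.3}$$

Let $\Theta=\exp(\sum_b\alpha_b\chi_b)$, with real $|\alpha_b|\le\alpha_*$. For $\mu$ of defect type, (A.3) gives $\Theta\mu\Theta^{-1}=\mu(1+J)$, where $J$ is diagonal and
$$\|J\|\le e^{C\alpha_*|X_\mu|/\ell}-1\le C\alpha_*\ell^{-1}e^{|X_\mu|}.$$
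By (2.3) and (3.1),
$$\operatorname{Re}\,\Theta(A+D_Y)\Theta^{-1}\ge(\nu-C\alpha_*/\ell)N. \tag{A.4}$$

For an arbitrary monomial, (A.2) gives $\|\Theta\mu\Theta^{-1}\|\le e^{C\alpha_*}e^{|X_\mu|}$. Since $e^{\alpha_*}$ and $\ell$ are bounded by powers of $1/\nu$, we can choose $p=p(d)$ so large that
$$\|\Theta G_Y\Theta^{-1}\|\le e^{C\alpha_*}\nu^p(2\ell)^d|Y|\le|Y|/\ell. \tag{A.5}$$

**Step 2: expansion of one time step.** Let $\Pi_Y$ project onto the configurations with no excited site outside $Y$. It commutes with $H_Y$. Let $P_I$ project onto the configurations whose set of blocks containing an excited site is exactly $I$. Thus $\Pi_Y=\sum_{I\subseteq Y}P_I$.

Fix $Y^*\subseteq\mathcal B$ and $Y_0\subseteq Y^*$. Apply Duhamel's formula to $e^{-\ell H_{Y^*}}P_{Y_0}$, with $H_{Y_0}$ as the unperturbed operator. Each inserted monomial $\mu_1$ has support in $Y^*$ but not in $Y_0$. Let $Y_1$ be the union of $Y_0$ and the blocks meeting that support.

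Expand the remaining evolution around $H_{Y_1}$, and continue. The sets grow strictly, so the process ends. We obtain
$$e^{-\ell H_{Y^*}}\Pi_{Y^*}=\sum_{Y\subseteq Y^*}\Phi(Y), \tag{A.6}$$
where
$$\Phi(Y)=\sum(-1)^n\prod_{j=1}^n(D+G)_{\mu_j}\int_{0<t_1<\dots<t_n<\ell}e^{-(\ell-t_n)H_{Y_n}}\mu_n\cdots\mu_1e^{-t_1H_{Y_0}}P_{Y_0}\,dt .$$
The sum runs over $n\ge0$, $Y_0$ and $\mu_1,\dots,\mu_n$ such that $Y_0\subsetneq\dots\subsetneq Y_n=Y$. In particular $n\le|Y|$, and $\Phi(Y)$ does not depend on $Y^*$. We have $\Phi(Y)=\Pi_Y\Phi(Y)\Pi_Y$ and $\Phi(\emptyset)=|\Omega^+\rangle\langle\Omega^+|$.

Say that two blocks *touch* if their distance is at most $1$. Blocks that do not touch are at distance greater than $\ell\ge2r_0$. If $Y$ splits into two parts that do not touch, then $e^{-\ell H_Y}\Pi_Y$ factorizes over these parts. Möbius inversion of (A.6) shows that $\Phi(Y)$ factorizes in the same way.

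**Step 3: the bound $\|\Phi(Y)\|\le\nu^{|Y|}$.** Fix one integrand. For $b\in Y$, let $t_b$ be the time at which $b$ enters the growing set, with $t_b=0$ for $b\in Y_0$. Define
$$\alpha_b(t)=\alpha_*\big(t/\ell-\mathbf 1_{t>t_b}\big)\quad(b\in Y),\qquad\alpha_b(t)=0\quad(b\notin Y).$$
Then $|\alpha_b|\le\alpha_*$, and the corresponding weight satisfies $\Theta(0)=\Theta(\ell)=1$. Each $\alpha_b$ rises slowly, which the damping pays for, and drops once, which produces a small factor.

Let $\xi(t)$ be the vector produced by the integrand up to time $t$. We follow the norm of $\Theta(t)\xi(t)$.

*Between insertions.* By (A.1), (A.4) and (A.5), the real part of the generator of $\Theta\xi$ is at most
$$(3^d\alpha_*/\ell+C\alpha_*/\ell-\nu)N+|Y|/\ell\le|Y|/\ell .$$
The total growth over $[0,\ell]$ is therefore at most $e^{|Y|}$.

*At time $0$.* On the range of $P_{Y_0}$ we have $\chi_b=1$ for $b\in Y_0$. The drop gives the factor $e^{-\alpha_*|Y_0|}$.

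*At an insertion from $D$.* Put $k_j=|Y_j\setminus Y_{j-1}|$ and $X=X_{\mu_j}$. The new blocks meet $X$. Both the input and the output of $\mu_j$ have an excited site in $X$. By (A.3),
$$\|\Theta(t_j+)\,\mu_j\,\Theta(t_j-)^{-1}\|\le e^{-\alpha_*k_j}e^{C\alpha_*|X|/\ell}\le e^{-\alpha_*k_j}e^{|X|}.$$

*At an insertion from $G$.* By (A.2) and $k_j\le C(1+|X|/\ell)$, the same norm is at most $e^{-\alpha_*k_j}e^{C\alpha_*}e^{|X|}$. Enlarge $p$ so that $e^{C\alpha_*}\nu^p\le1$ for this constant too.

The drops multiply to $e^{-\alpha_*|Y|}$. Each sum over $\mu_j$ contributes at most $2(2\ell)^d|Y|$. The time integral contributes $\ell^n/n!$, and there are $2^{|Y|}$ choices of $Y_0$. With $\beta=2\ell(2\ell)^d$,
$$\|\Phi(Y)\|\le(2e^{1-\alpha_*})^{|Y|}\sum_{n\le|Y|}\frac{(\beta|Y|)^n}{n!}\le(2e^{2-\alpha_*}\beta)^{|Y|}\le(C\nu^2)^{|Y|}\le\nu^{|Y|}.$$

**Step 4: the trace.** By (A.6) with $Y^*=\mathcal B$,
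$$\operatorname{Tr}e^{-k\ell H}=\sum_{Y_1,\dots,Y_k}\operatorname{Tr}\big[\Phi(Y_k)\cdots\Phi(Y_1)\big].$$
View $(Y_1,\dots,Y_k)$ as a subset of $\mathcal B\times\mathbb Z/k\mathbb Z$. Call two cells adjacent if their blocks touch and their times differ by at most $1$. This graph has degree less than $3^{d+1}$.

Write the trace as a sum over intermediate configurations. The configuration between $\Phi(Y_j)$ and $\Phi(Y_{j+1})$ is $+$ outside $Y_j\cap Y_{j+1}$. A block in this intersection gives two adjacent cells. Together with Step 2, this shows that the trace is a product of weights $\mathfrak z(\gamma)$ over the connected components $\gamma$.

If $\gamma$ misses a time layer, its weight contains the rank-one factor $\Phi(\emptyset)$, and $|\mathfrak z(\gamma)|\le\nu^{|\gamma|}$. Otherwise $|\gamma|\ge k$ and $|\mathfrak z(\gamma)|\le q^{|\Lambda|}\nu^{|\gamma|}$. At fixed $\Lambda$ and for large $k$, all weights thus obey $|\mathfrak z(\gamma)|\le\nu^{|\gamma|/2}$.

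For small $\nu_0$, the Kotecký–Preiss theorem [KP] applies. It states that the partition function is the exponential of an absolutely convergent sum over clusters. It also states that the terms containing a given cell, taken in absolute value and multiplied by $e^{\text{total size}}$, sum to at most $1$.

Clusters of total size less than $k/2$ lift to $\mathcal B\times\mathbb Z$, and their weights do not depend on $k$. Let $F$ be the sum of the cluster terms on $\mathcal B\times\mathbb Z$ whose earliest time is $0$. Then
$$\operatorname{Tr}e^{-k\ell H}=\exp\big(kF+O(k|\mathcal B|e^{-k/2})\big)=e^{kF}\big(1+O(e^{-k/3})\big)\qquad(k\to\infty).$$

**Step 5: the spectrum.** Let $E_i$ be the eigenvalues of $H$, listed with algebraic multiplicity, and put $\theta_i=e^{-\ell E_i-F}$. Step 4 shows that
$$\sum_i\frac1{1-t\theta_i}-\frac1{1-t}$$
is holomorphic for $|t|<e^{1/3}$. Hence exactly one $\theta_i$ equals $1$, and all the others have modulus at most $e^{-1/3}$. The corresponding eigenvalue $E$ is algebraically simple, and
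$$\operatorname{Re}(E'-E)\ge\frac1{3\ell}\ge\frac{\nu^2}4$$
for every other eigenvalue $E'$.

It remains to bound $E$. At $G=0$ we have $E=0$, since $(A+D)\Omega^+=0$ and $\operatorname{Re}(A+D)\ge0$. For $G\ne0$, replace $G$ by $\zeta G$ with $|\zeta|\le\nu^p/\|G\|_1$. The selected eigenvalue is holomorphic in $\zeta$, is bounded by $C|\Lambda|$, and vanishes at $\zeta=0$. The Schwarz lemma at $\zeta=1$ gives $|E|\le C|\Lambda|\nu^{-p}\|G\|_1$. $\square$

## References

[ADHH] D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems, Commun. Math. Phys. 354 (2017).

[BBCK] M. Biskup, C. Borgs, J. T. Chayes, R. Kotecký, Partition function zeros at first-order phase transitions: Pirogov–Sinai theory, J. Stat. Phys. 116 (2004).

[BHM] S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010).

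[BKU] C. Borgs, R. Kotecký, D. Ueltschi, Low temperature phase diagrams for quantum perturbations of classical spin systems, Commun. Math. Phys. 181 (1996).

[BT] E. Bedford, B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).

[CC] C. G. Callan, S. Coleman, Fate of the false vacuum. II, Phys. Rev. D 16 (1977).

[CT] J. M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, Commun. Math. Phys. 34 (1973).

[DFF] N. Datta, R. Fernández, J. Fröhlich, Low-temperature phase diagrams of quantum lattice systems. I, J. Stat. Phys. 84 (1996).

[DFFR] N. Datta, R. Fernández, J. Fröhlich, L. Rey-Bellet, Low-temperature phase diagrams of quantum lattice systems. II, Helv. Phys. Acta 69 (1996).

[DFPR] S. Del Vecchio, J. Fröhlich, A. Pizzo, S. Rossi, Lie–Schwinger block-diagonalization and gapped quantum chains: analyticity of the ground-state energy, J. Funct. Anal. 279 (2020).

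[DKLOR] W. De Roeck, V. Khemani, Y. Li, N. O'Dea, T. Rakovszky, LDPC stabilizer codes as gapped quantum phases: stability under graph-local perturbations, arXiv preprint (2024).

[FP] J. Fröhlich, A. Pizzo, Lie–Schwinger block-diagonalization and gapped quantum chains, Commun. Math. Phys. 375 (2020).

[FrP] S. Friedli, C.-É. Pfister, On the singularity of the free energy at a first order phase transition, Commun. Math. Phys. 245 (2004).

[FZ] P. Fonseca, A. Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, J. Stat. Phys. 110 (2003).

[Ho] L. Hörmander, *Notions of Convexity*, Birkhäuser (1994).

[I] S. N. Isakov, Nonanalytic features of the first order phase transition in the Ising model, Commun. Math. Phys. 95 (1984).

[KP] R. Kotecký, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103 (1986).

[KT] T. Kennedy, H. Tasaki, Hidden symmetry breaking and the Haldane phase in $S=1$ quantum spin chains, Commun. Math. Phys. 147 (1992).

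[L] J. S. Langer, Theory of the condensation point, Ann. Phys. 41 (1967).

[M] J. Moser, Convergent series expansions for quasi-periodic motions, Math. Ann. 169 (1967).

[R] S. B. Rutkevich, Decay of the metastable phase in $d=1$ and $d=2$ Ising models, Phys. Rev. B 60 (1999).

[Si] B. Simon, Coupling constant analyticity for the anharmonic oscillator, Ann. Phys. 58 (1970).

[So] A. D. Sokal, An improvement of Watson's theorem on Borel summability, J. Math. Phys. 21 (1980).

[Y] D. A. Yarotsky, Ground states in relatively bounded quantum perturbations of classical lattice systems, Commun. Math. Phys. 261 (2006).

[YSL] C. Yin, F. M. Surace, A. Lucas, Theory of metastable states in many-body quantum systems, Phys. Rev. X 15 (2025); arXiv:2408.05261.
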